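\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[body={15cm,21.5cm},centering]{geometry}
\newtheorem{theor}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pm}{\mathbb P}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Hc}{\mathcal H^{d-1}}
\newcommand{\Nc}{\mathcal N}
\newcommand{\e}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\dn}{\bar\nabla}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Lp}[1]{{L^{#1}(\Omega)}}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

\title[Displacement in optimal matching]{Optimal matching of random points\\and the fluctuations of the displacement}
\author{Claude}
\date{Autonomous unpublished manuscript}

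\begin{document}

\begin{abstract}
This work concerns the quadratic optimal transport from the Lebesgue measure to independent uniform points of unit density on a large torus. In 2014, Caracciolo, Lucibello, Parisi, and Sicuro predicted that the displacement behaves on large scales like the Coulomb field of the points. Goldman and Huesmann bounded the error on averages at scale $r$ by $O(r^{-1})$ in dimension $d\ge3$. They deduced Gaussian fluctuations on all mesoscopic scales for $d=3$ and conjectured the same for $d\ge4$, where their bound is no smaller than the signal. We prove this conjecture. We show, uniformly in the size of the torus, that the error has order $r^{-2}$ for $d=3$ and $r^{-1-d/2}$ for $d\ge4$, with upper and lower bounds that match up to an arbitrarily small power of $r$. The proof adapts the splitting into linear and nonlinear responses that Duerinckx and Gloria devised for sedimenting suspensions.

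\bigskip\noindent
{\sc MSC-class:} 49Q22; 60F05; 60G55; 35R60; 35J96.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{General overview}
This article identifies the large-scale fluctuations of the displacement in the optimal matching problem in every dimension $d\ge3$. We place $L^d$ independent uniform points in a periodic box of side $L$ and give each of them a cell of unit volume, so as to minimize the mean squared distance between a location $x$ and the point $T(x)$ that serves it. The displacement $D=T-\Id$ depends on all the points in a nonlinear and nonlocal way. We study its averages on scales $1\le r\le L$, with no restriction on the ratio $L/r$.

The physics literature predicts these averages by linearization, cf.~Section~\ref{sec:phys}. We determine the size of the linearization error and thereby confirm the prediction. The argument has three ingredients.
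\begin{enumerate}[\quad$\bullet$]
\item \emph{Sensitivity calculus:} In their study of sedimentation, Duerinckx and Gloria~\cite{DG} split the effect of a change of particle positions into a linear and a nonlinear response, and showed that the second is more local by one length scale. We find the same structure here. When the points flow along a field $\nabla\xi$, the linear response involves $\nabla\xi$, while the rearrangement of the cells only involves $\nabla^2\xi$.
\smallskip
\item \emph{Move-point variance inequality:} In~\cite{DG}, hyperuniformity is encoded by a variance inequality whose leading term moves points without adding any. Independent points are not hyperuniform. We show that they satisfy such an inequality with one extra term, which measures the response to collective motions. Both terms are evaluated in the unperturbed tessellation. This matters because adding a point would alter all the cells.
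\smallskip
\item \emph{Weighted regularity:} The linearized problem is a finite-volume scheme on the random cells, with degenerate conductances. Its consistency with the Laplacian gives a weighted energy estimate, which takes the place of the annealed regularity theory used in~\cite{DG}.
\end{enumerate}

\subsection{Review of the physics literature}\label{sec:phys}
Let $\mu$ be the sum of Dirac masses at the points. Caracciolo, Lucibello, Parisi, and Sicuro~\cite{CLPS} proposed to linearize the Monge--Amp\`ere equation for optimal matching, which in our setting gives
\begin{equation}\label{eq:ansatz}
D\approx\nabla u,\qquad-\triangle u=\mu-1;
\end{equation}
see also~\cite{CS} for the resulting correlations. The field $\nabla u$ is a sum of independent contributions. Its averages at scale $r$ have size $r^{1-d/2}$ and are asymptotically Gaussian. However, $\mu$ is singular, and the neglected terms are of order one at the scale of the cells. The ansatz thus requires them to cancel on average, and the required cancellation becomes stronger as $d$ grows.

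\subsection{Discussion of the model}
Let $d\ge3$ and $L\ge2$, with $N:=L^d$ an integer. We identify functions on $Q_L:=\R^d/L\Z^d$ with periodic functions on $\R^d$. Let $X=(X_1,\ldots,X_N)$ be independent uniform points of $Q_L$, defined on a probability space $(\Omega,\Pm)$. Let $\Pc\subset\R^d$ be their periodic extension, whose elements we call \emph{sites}, and set $\mu:=\sum_{y\in\Pc}\delta_y$.

The optimal map $T:\R^d\to\Pc$ minimizes $\int_{Q_L}|D|^2$ among maps such that $D:=T-\Id$ is periodic and $T_\#dx=\mu$. By duality~\cite{AHA,CE}, there are periodic weights $(h_y)_{y\in\Pc}$ such that $T=y$ almost everywhere on the Laguerre cell
\begin{equation}\label{eq:cell}
I_y:=\big\{x:\varphi_y(x)\ge\varphi_z(x)\ \text{for all }z\in\Pc\big\},\qquad\varphi_y(x):=h_y-\tfrac12|x-y|^2.
\end{equation}
Conversely, any periodic weights for which all cells have unit volume produce the optimal map. The cells are convex polytopes with $I_y\subset y+[-\frac L2,\frac L2]^d$. The field $D$ is stationary, and $D=\nabla\psi$ for the periodic potential $\psi:=\max_y\varphi_y$.

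Let $u$ be the periodic mean-zero solution of the Poisson equation in~\eqref{eq:ansatz}. Since $T_\#dx=\mu$, we have for all $\zeta\in C^\infty(Q_L)$,
\begin{equation}\label{eq:taylor}
\int_{Q_L}\nabla\zeta\cdot(\nabla u-D)=\int_{Q_L}\big(\zeta(T)-\zeta-\nabla\zeta\cdot D\big).
\end{equation}

\subsection{Informal statement of the results}
Up to an arbitrarily small loss in the exponent, the average of $D-\nabla u$ at scale $r$ has size
\[r^{-2}\quad\text{if $d=3$},\qquad r^{-1-\frac d2}\quad\text{if $d\ge4$},\]
uniformly in $L$, cf.~Theorem~\ref{th:lin}. This is much smaller than $r^{1-d/2}$. Hence the rescaled displacement converges to a curl-free Gaussian free field on all scales $1\ll r\ll L$, cf.~Theorem~\ref{th:gff}. We do not remove the small loss, and we do not treat other costs or the matching of two point sets.

\subsection{Relation to previous works}
The ansatz~\eqref{eq:ansatz} was first made rigorous for $d=2$, for the cost in~\cite{AST} and for the map on the macroscopic scale in~\cite{AGT}. Goldman, Huesmann, and Otto~\cite{GHO} then developed a large-scale regularity theory that reaches down to the scale of the cells.

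The closest work is that of Goldman and Huesmann~\cite{GH}. Building on~\cite{GHO}, they bounded the linearization error by $O(r^{-1})$ for $d\ge3$, cf.~\eqref{eq:GH}. They deduced Theorem~\ref{th:gff}(ii) for $d=3$, and proved a renormalized version for $d=2$. They stated that the result should hold for $d>3$, where their estimate is insufficient. To our knowledge this has remained open, and $O(r^{-1})$ has remained the best bound uniform in $L$. We use their bound as an a priori estimate and follow their tightness argument.

Recently, Feng and Mordant~\cite{FM} and Feng~\cite{Feng} determined the variance and the limit law of the total cost, for $2\le d\le4$ and $d\ge5$ respectively. Limit theorems for other macroscopic transport functionals appear in~\cite{Kono}. The present problem is to localize to scales $r\ll L$ with constants independent of $L$, and we do not use these results.

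Several of our tools are classical. The differential calculus of Laguerre cells is that of~\cite{KMT,GKL}. The consistency of two-point fluxes and the Aubin--Nitsche duality argument come from numerical analysis, see e.g.~\cite{EGH}. Random minimal radii are standard in stochastic homogenization~\cite{AS,GNO}. Lemma~\ref{lem:var} is related in spirit to the multiscale Poincar\'e inequality for particle systems of~\cite{GGM}.

\subsection*{Notation}
\begin{enumerate}[$\bullet$]
\item Constants $C$, and those implicit in $\lesssim,\gtrsim,\simeq,\ll$, depend only on $d$ and on the indicated parameters. They never depend on $r$ or $L$.
\item We write $B_r(x)$ for balls, $B(x):=B_1(x)$, and $B:=B(0)$. We set $|x|_L:=\operatorname{dist}(x,L\Z^d)$ and $\langle x\rangle:=1+|x|_L$.
\item The norm of $L^2(Q_L)$ is $\|\cdot\|$, and that of $L^2(Q_L,\sigma)$ is $\|\cdot\|_\sigma$. The gradient with respect to $X_n$ is $\nabla_n$.
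\item We set $f_r:=r^{-d}f(\cdot/r)$, and we fix a radial $\eta\in C_c^\infty(B)$ with $\eta\ge0$ and $\int\eta=1$.
\item The mean-zero periodic Green's function $G_L$ satisfies $|\nabla^kG_L(x)|\lesssim_k|x|_L^{2-d-k}$.
\item We use Rosenthal's inequality in the following form, for $p<\infty$:
\begin{equation}\label{eq:ros}
\Big\|\sum_n\zeta(X_n)-\int_{Q_L}\zeta\Big\|_{\Lp p}\lesssim_p\|\zeta\|+\sup|\zeta|.
\end{equation}
\end{enumerate}

\section{Main results}

\subsection{Linearization error}
The displacement can be sampled either at its origin $x$ or at its endpoint $T(x)$. For $f\in C_c^\infty(B)^d$, the two corresponding errors are
\[\mathcal E_r(f):=\int_{\R^d}f_r\cdot(D-\nabla u),\qquad\mathcal E_r'(f):=\int_{\R^d}f_r(T)\cdot D-\int_{\R^d}f_r\cdot\nabla u.\]
Set $\kappa_3(r):=r^{1/2}$, and $\kappa_d(r):=1$ for $d\ge4$.

\begin{theor}[Linearization error]\label{th:lin}
Let $d\ge3$.
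\begin{enumerate}[(i)]
\item For all $f\in C_c^\infty(B)^d$, $1\le r\le L$, $p<\infty$, and $\e>0$,
\[\|\mathcal E_r(f)\|_{\Lp p}+\|\mathcal E_r'(f)\|_{\Lp p}\lesssim_{f,p,\e}r^{-1-\frac d2+\e}\,\kappa_d(r).\]
\item There exists $f\in C_c^\infty(B)^d$ such that for all $1\ll r\le L/2$,
\[\|\mathcal E_r'(f)\|_{\Lp2}\gtrsim r^{-1-\frac d2}\,\kappa_d(r).\]
\end{enumerate}
\end{theor}

\subsection{Scaling limit}
The curl-free Gaussian free field $\nabla\Psi$ is the centered Gaussian random distribution on $\R^d$ with $\Var[\nabla\Psi(f)]=\int_{\R^d}\phi_f^2$, where $\phi_f\in L^2(\R^d)$ solves $\triangle\phi_f=\nabla\cdot f$. For $f\in C_c^\infty(\R^d)^d$, define
\[Z(f):=r^{\frac d2-1}\int_{\R^d}f_r\cdot D,\qquad Z'(f):=r^{\frac d2-1}\int_{\R^d}f_r(T)\cdot D.\]

\begin{theor}[Gaussian fluctuations]\label{th:gff}
Let $d\ge3$, and let $r\uparrow\infty$ and $L/r\uparrow\infty$ at arbitrary rates.
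\begin{enumerate}[(i)]
\item For $1<p<\infty$ and $\gamma>\frac d2-1$, the field $Z$ converges in law to $\nabla\Psi$ in $W^{-\gamma,p}_{\rm loc}$.
\item For $2\le p<\infty$ and $\gamma>d(1-\frac1p)$, the field $Z'$ converges in law to $\nabla\Psi$ in $W^{-\gamma,p}_{\rm loc}$.
\end{enumerate}
In both cases, the norm on any fixed ball has bounded moments of all orders.
\end{theor}

Up to a sign and a change of units, $Z'$ is the field studied in~\cite{GH}, and item~(ii) is the statement conjectured there for $d>3$.

\subsection{Heuristic proof: the two responses}
This paragraph is only motivation. By~\eqref{eq:taylor}, the error is roughly $\frac12\int\nabla^2\zeta:D\otimes D$. Bounding $D\otimes D$ by a constant gives the rate $r^{-1}$. To do better, we must show that averages of $D\otimes D$ concentrate.

If the points flow along $\nabla\xi$, then $T$ is changed to roughly $T+\nabla\xi$. The linear response of $\frac12\int A:D\otimes D$, for symmetric $A$, is therefore $\int\nabla\xi\cdot A\nabla\psi$. An integration by parts trades one derivative of $\xi$ for a factor $\psi$. Like the fluid velocity in~\cite{DG}, this potential has critical dimension four, and its growth accounts for the factor $\kappa_d$. The nonlinear response comes from the motion of the faces of the cells. It vanishes when $\nabla\xi$ is constant, so it carries the additional derivative from the start.

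\section{Linearization error}

\subsection{Structure of the proof}
The main step is a concentration estimate for observables that are quadratic in the displacement to leading order.

\begin{prop}[Fluctuation scaling]\label{prop:fluc}
Let $r\ge1$ and $\theta(x):=(1+|x|_L/r)^{-d}$. Let $\Phi\in C^\infty(\R^d\times\R^d)$ be invariant under the diagonal action of $L\Z^d$. Assume that there is a smooth periodic matrix field $A$ such that for all $x,y$,
\begin{equation}\label{eq:class}
\begin{gathered}
|A(x)|+(r+|x|_L)|\nabla A(x)|\le\theta(x),\\
|\nabla_y\Phi(x,y)-A(x)(y-x)|\le|y-x|^2\sup_{[x,y]}\frac{\theta}{r+|\cdot|_L}.
\end{gathered}
\end{equation}
Then $Y:=\int_{Q_L}\Phi(x,T(x))\,dx$ is a Lipschitz function of $X$, and for all $p<\infty$ and $\e>0$,
\[\|Y-\E Y\|_{\Lp p}\lesssim_{p,\e}r^{\frac d2+\e}\,\kappa_d(r).\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{th:lin}(i)]
We periodize $f_r$ and let $\zeta$ be the periodic mean-zero solution of $\triangle\zeta=\nabla\cdot f_r$. The bounds on $G_L$ give
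\begin{equation}\label{eq:zeta}
|\nabla^k\zeta(x)|\lesssim_{f,k}(r+|x|_L)^{1-d-k}.
\end{equation}
For later use, we note that~\eqref{eq:ros} then yields, independently of Proposition~\ref{prop:fluc},
\begin{equation}\label{eq:linear}
\int_{Q_L}f_r\cdot\nabla u=\sum_n\zeta(X_n),\qquad\Big\|\int_{Q_L}f_r\cdot\nabla u\Big\|_{\Lp p}\lesssim_{f,p}r^{1-\frac d2}.
\end{equation}
As $D-\nabla u$ is a periodic gradient, identity~\eqref{eq:taylor} gives $\mathcal E_r(f)=-Y_1$ and $\mathcal E_r'(f)=Y_2-Y_1$, where $Y_1,Y_2$ are associated with
\[\Phi_1:=\zeta(y)-\zeta(x)-\nabla\zeta(x)\cdot(y-x),\qquad\Phi_2:=(f_r(y)-f_r(x))\cdot(y-x).\]
By~\eqref{eq:zeta}, both satisfy~\eqref{eq:class} up to a factor $C_fr^{-d-1}$, with $A=\nabla^2\zeta$ and $A=\nabla f_r+(\nabla f_r)^T$ respectively. Moreover, $\int_{Q_L}\Phi_i(x,x+w)\,dx=0$ for every fixed $w\in\R^d$. Since the law of $D(x)$ does not depend on $x$, this gives $\E Y_i=0$. Proposition~\ref{prop:fluc} concludes the proof.
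\end{proof}

\subsection{Preliminaries}

\subsubsection{Move-point variance inequality}
For a Lipschitz function $F$ of $X$, we measure the response to collective motions by
\[\Nc[F]:=\sup\Big\{\sum_n\nabla(\eta*\xi)(X_n)\cdot\nabla_nF\ :\ \xi\in H^2(Q_L),\ \|\nabla^2\xi\|\le1\Big\}.\]
The following is proved in Appendix~\ref{app}.

\begin{lem}\label{lem:var}
For all symmetric Lipschitz $F:Q_L^N\to\R$ and all $p\in\{2,4,8,\ldots\}$,
\[\|F-\E F\|_{\Lp p}\lesssim_p\Big\|\Big(\sum_n|\nabla_nF|^2\Big)^{\frac12}\Big\|_{\Lp p}+\|\Nc[F]\|_{\Lp p}.\]
\end{lem}

\subsubsection{A priori bounds}
We use the annealed estimate of Goldman and Huesmann, displayed in the introduction of~\cite{GH}. In our notation, for $d\ge3$, $1\le s\ll L$, and $p<\infty$, it reads
\begin{equation}\label{eq:GH}
\Big\|\int_{\R^d}\eta_s(T(x))\Big(D(x)-\int_{\R^d}\eta_s\nabla u\Big)dx\Big\|_{\Lp p}\lesssim_ps^{-1}.
\end{equation}

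\begin{lem}\label{lem:apriori}
The following hold for all $p<\infty$.
\begin{enumerate}[(i)]
\item Given $0<\e\le\frac12$ and $r,R_0\ge1$, let $R$ be the smallest number $\ge\max\{r,R_0\}$ such that
\begin{equation}\label{eq:good}
|x-y|\le(R+|y|_L)^\e\qquad\text{for all $y\in\Pc$ and $x\in I_y$}.
\end{equation}
Then $\|R\|_{\Lp p}\lesssim_{p,\e,R_0}r$.
\item For all $x$, we have $\|\psi(x)-\psi(0)\|_{\Lp p}\lesssim_p\kappa_d(\langle x\rangle)\log(1+\langle x\rangle)$.
\end{enumerate}
\end{lem}

\begin{proof}
We proceed in three steps.

\step1 Size of the cells: proof that for all $s\ge1$ and $q<\infty$,
\begin{equation}\label{eq:tail}
\Pm\big[\,|x_0-y_0|>Cs\text{ for some $y_0\in\Pc\cap B_s$ and $x_0\in I_{y_0}$}\big]\lesssim_qs^{-q}.
\end{equation}
Since $|x_0-y_0|\lesssim L$, we may assume $s\ll L$. Set $M_s(z):=\int_{\R^d}\eta_s(T(x)-z)D(x)\,dx$. By~\eqref{eq:GH}, \eqref{eq:linear}, \eqref{eq:ros}, and stationarity, we have $\|M_s(z)\|_{\Lp q}\lesssim_q1$.

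Let $w:=x_0-y_0$. The definition~\eqref{eq:cell} gives $(T(x)-y_0)\cdot(x-x_0)\ge0$, that is,
\[(T(x)-y_0)\cdot w\le|T(x)-y_0|^2-(T(x)-y_0)\cdot D(x).\]
Among the $2d$ points $\pm4\sqrt d\,s\,e_k$, choose $c$ with $c\cdot w\ge4s|w|$. The left-hand side is then at least $s|w|$ when $T(x)\in B_{2s}(c)$. Multiply by $\vartheta(T(x)-c)$, where $\vartheta:=\eta_s*\eta_s$, and integrate over $x$. Using
\[\vartheta(y-c)(y-y_0)=\int_{\R^d}\eta_s(y-z)\,\eta_s(z-c)\,(2z-c-y_0)\,dz,\]
we obtain
\[(|w|-Cs)\,(\vartheta*\mu)(c)\lesssim(\eta_s*|M_s|)(c).\]
By~\eqref{eq:ros}, $\|(\vartheta*\mu)(c)-1\|_{\Lp q}\lesssim_qs^{-d/2}$. Outside an event of probability $O(s^{-q})$, all $2d$ choices of $c$ thus satisfy $(\vartheta*\mu)(c)\ge\frac12$ and $(\eta_s*|M_s|)(c)\le s$. This proves~\eqref{eq:tail}.

\step2 Proof of~(i).\\
Let $\Lambda(x)$ be the largest distance from a site in $B(x)$ to a point of its cell. By~\eqref{eq:tail} and stationarity, $\|\Lambda(x)\|_{\Lp q}\lesssim_q1$. Cover $Q_L$ by balls $B(x_j)$ with bounded overlap. For $t\ge\max\{r,R_0,2\}$ and $q\e>d$,
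\[\Pm[R>t]\le\sum_j\Pm\big[\Lambda(x_j)>(t-1+|x_j|_L)^\e\big]\lesssim_{q,\e}t^{d-q\e},\]
and~(i) follows. Taking $r=1$ and using stationarity, we deduce in particular that $\sup_{B(x)}|D|$ has bounded moments of all orders.

\step3 Proof of~(ii).\\
By the last remark, we may replace $\psi$ by $\eta*\psi$. Let $\zeta:=(\eta*G_L)(\cdot-x)-\eta*G_L$. By~\eqref{eq:taylor},
\[(\eta*\psi)(x)-(\eta*\psi)(0)=\int_{Q_L}\nabla\zeta\cdot D=\sum_n\zeta(X_n)-\int_{Q_L}\big(\zeta(T)-\zeta-\nabla\zeta\cdot D\big).\]
We have $|\nabla^k\zeta|\lesssim\omega_k+\omega_k(\cdot-x)$ with $\omega_k(y):=\langle y\rangle^{2-d-k}\min\{1,\langle x\rangle/\langle y\rangle\}$. By~\eqref{eq:ros}, the sum has moments bounded by $1+\|\omega_0\|\lesssim\kappa_d(\langle x\rangle)\log(1+\langle x\rangle)$. Since $\omega_2(y+w)\le(1+|w|)^{d+1}\omega_2(y)$, the last integral is bounded by
\[C\int_{Q_L}\big(\omega_2+\omega_2(\cdot-x)\big)(1+|D|)^{d+3}.\]
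Its moments are in turn bounded by $\int_{Q_L}\omega_2\lesssim\log(1+\langle x\rangle)$.
\end{proof}

\subsubsection{Sensitivity formula}
Let $\Gamma$ be the union of the $(d-1)$-dimensional faces $I_y\cap I_z$. We orient the faces periodically. On the face oriented from $y$ to $z$, and for a periodic function $w$ on $\Pc$, set
\[\ell:=|z-y|,\qquad\nu:=\frac{z-y}\ell,\qquad\dn w:=\frac{w_z-w_y}\ell,\qquad m:=\ell\,\Hc|_\Gamma.\]
Since $\nu$ is the unit normal pointing from $I_y$ to $I_z$, we have in the sense of distributions
\begin{equation}\label{eq:BV}
\nabla(w\circ T)=(\dn w)\,\nu\,m.
\end{equation}
Given a bounded periodic function $g$ on $\Gamma$, we denote by $\dn v$ its orthogonal projection onto discrete gradients. Thus $v$ is periodic and
\begin{equation}\label{eq:v}
\int_{Q_L}(g-\dn v)\,\dn w\,dm=0\qquad\text{for all periodic $w$}.
\end{equation}
By convention, $g$ changes sign when a face is reversed. Then~\eqref{eq:v} states that $\int_{\partial I_y}(g-\dn v)\,d\Hc=0$ for every site $y$, the faces being oriented outward.

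\begin{lem}\label{lem:sens}
Let $\Phi$ be smooth and invariant under the diagonal action of $L\Z^d$. Then $Y=\int_{Q_L}\Phi(x,T(x))\,dx$ is a $C^1$ function of $X$ on the set where the points are distinct. If the sites move with periodic velocities $(\dot y)_{y\in\Pc}$, then
\begin{equation}\label{eq:sens}
\dot Y=\sum_n\dot X_n\cdot\int_{I_{X_n}}\nabla_y\Phi(x,X_n)\,dx+\int_{Q_L}(g-\dn v)\,b\,dm,
\end{equation}
where $v$ is given by~\eqref{eq:v} and, on the face oriented from $y$ to $z$,
\[g(x):=\frac{\Phi(x,z)-\Phi(x,y)}\ell,\qquad b(x):=\frac{(x-z)\cdot\dot z-(x-y)\cdot\dot y}\ell.\]
If $\dot y=\nabla\zeta(y)$ for some $\zeta\in C^\infty(Q_L)$, then $b$ can be replaced in~\eqref{eq:sens} by
\begin{equation}\label{eq:tau}
b+\dn\zeta=\frac{\tau_x(z)-\tau_x(y)}\ell,\qquad\tau_x(y):=\zeta(y)+(x-y)\cdot\nabla\zeta(y).
\end{equation}
\end{lem}

\begin{proof}
View the cells as functions of $(X,h)$. Near the optimal weights they all have nonempty interior, so no three of the functions $\varphi_y$ coincide on a face. Integrals of smooth functions over the cells are therefore $C^1$ in $(X,h)$, with derivatives given by the motion of the faces; see also~\cite{KMT,GKL}.

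On the face from $y$ to $z$, the function $\varphi_z-\varphi_y$ has spatial gradient $\ell\nu$ and time derivative $\ell(b+\dn\dot h)$. Hence $I_z$ advances into $I_y$ at normal speed $b+\dn\dot h$. For fixed values $w$ attached to the labels of the points, this gives
\[\frac d{dt}\int_{Q_L}w\circ T=\int_{Q_L}(b+\dn\dot h)\,\dn w\,dm.\]
By~\eqref{eq:BV}, $\dn w$ vanishes only for constant $w$. The differential of the volumes with respect to $h$ is thus invertible modulo constants, and the implicit function theorem shows that the optimal weights are $C^1$ in $X$.

For these weights the volumes are constant, so $b+\dn\dot h$ is orthogonal to discrete gradients. The contribution of the faces to $\dot Y$ is therefore
\[\int_{Q_L}g\,(b+\dn\dot h)\,dm=\int_{Q_L}(g-\dn v)(b+\dn\dot h)\,dm=\int_{Q_L}(g-\dn v)\,b\,dm,\]
where the last equality is~\eqref{eq:v}. The final assertion also follows from~\eqref{eq:v}.
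\end{proof}

The gain of a derivative in the nonlinear response is visible in~\eqref{eq:tau}, since
\begin{equation}\label{eq:gain}
\nabla_y\tau_x(y)=\nabla^2\zeta(y)\,(x-y).
\end{equation}

\subsubsection{Weighted regularity}\label{sec:weight}
This paragraph is deterministic. We fix $0<\e\ll1$, assume~\eqref{eq:good} for some $R\ge R_0$, where $R_0=R_0(d,\e)$ is large enough, and set
\[\vr(x):=R+|x|_L.\]
Multiplicative constants may depend on $\e$, but the constants $C$ in exponents $C\e$ depend only on $d$. We write $B_*(x)$ for the ball of center $x$ and radius $C\vr(x)^\e$, where $C$ may increase from line to line. For $R_0$ large, $\vr\simeq\vr(x)$ on this ball.

By~\eqref{eq:good}, a cell that meets $B_*(x)$ lies, together with its site, in a larger ball $B_*(x)$. As cells are convex and have unit volume, we get
\begin{equation}\label{eq:geom}
\Hc(\partial I_y)\lesssim\vr(y)^{C\e},\qquad\mu(B_*(x))+m(B_*(x))\lesssim\vr(x)^{C\e}.
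\end{equation}
By Fubini's theorem, for $\sigma\in\{dx,\mu,m\}$, any periodic measure $\sigma'\ge0$, and $|\beta|\le2d$,
\begin{equation}\label{eq:fub}
\int_{Q_L}\vr(x)^\beta\,\sigma'(B_*(x))\,d\sigma(x)\lesssim\int_{Q_L}\vr^{\beta+C\e}\,d\sigma'.
\end{equation}
For $\xi\in H^2(Q_L)$ and $s\ge1$, the H\"older and Poincar\'e--Sobolev inequalities give
\begin{equation}\label{eq:hardy}
\|(s+|\cdot|_L)^{-1-\e}\nabla\xi\|\lesssim\|\nabla\xi\|_{L^{2d/(d-2)}(Q_L)}\lesssim\|\nabla^2\xi\|.
\end{equation}
Set $\tilde\xi:=\eta*\xi$ and $[\xi]_k(x):=\sup_{B_*(x)}|\nabla^k\tilde\xi|$. Since $[\xi]_k(x)^2\lesssim\int_{B_*(x)}|\nabla^k\xi|^2$, we deduce from~\eqref{eq:fub} and~\eqref{eq:hardy} that for $\sigma\in\{dx,m\}$,
\begin{equation}\label{eq:test}
\|\vr^{-1-C\e}[\xi]_1\|_\sigma+\|\vr^{-C\e}[\xi]_2\|_\sigma\lesssim\|\nabla^2\xi\|.
\end{equation}

\begin{lem}\label{lem:reg}
In this setting, the solution $v$ of~\eqref{eq:v} satisfies
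\begin{equation}\label{eq:weighted}
\|\vr^{\frac12}\dn v\|_m\lesssim R^{-\frac12+C\e}\,\|\vr^{1+C\e}g\|_m,
\end{equation}
and for every site $y$,
\begin{equation}\label{eq:current}
\int_{\partial I_y}|\dn v|\,d\Hc\lesssim\vr(y)^{C\e}\Big(\sup_{\Gamma\cap B_*(y)}|g|+\int_{B_*(y)}|\dn v|\,dm\Big).
\end{equation}
\end{lem}

\begin{proof}
Let $V:=v\circ T$, normalized by $\int_{Q_L}V=0$. We proceed in three steps.

\step1 Caccioppoli estimate: proof that
\begin{equation}\label{eq:cacc}
\|\vr^{\frac12}\dn v\|_m\lesssim\|\vr^{\frac12}g\|_m+\|\vr^{-\frac12+C\e}\,\eta*V\|+\|\vr^{-\frac12+C\e}\dn v\|_m.
\end{equation}
On the face from $y$ to $z$, write $\hat w:=\frac12(w_y+w_z)$. Then $\dn(\vr v)=\hat\vr\,\dn v+\hat v\,\dn\vr$, with $|\dn\vr|\le1$ and $\hat\vr\simeq\vr$. Testing~\eqref{eq:v} with $w=\vr v$ and using Young's inequality, we get
\[\|\vr^{\frac12}\dn v\|_m\lesssim\|\vr^{\frac12}g\|_m+\|\vr^{-\frac12}\hat v\|_m.\]
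For $x$ on this face, the ball $B_*(x)$ contains $B_2(x)$ and the two cells, which have unit volume. The $L^1$ Poincar\'e inequality for $V$ on that ball and~\eqref{eq:BV} give
\[|\hat v(x)|\lesssim\int_{B(x)}|\eta*V|+\vr(x)^\e\int_{B_*(x)}|\dn v|\,dm.\]
We square this and use the Cauchy--Schwarz inequality, \eqref{eq:geom}, and~\eqref{eq:fub}. This yields~\eqref{eq:cacc}.

\step2 Duality argument: proof of~\eqref{eq:weighted}.\\
Let $\xi$ be the periodic solution of $-\triangle\xi=\eta*V$, so that $\|\nabla^2\xi\|=\|\eta*V\|$. By~\eqref{eq:BV}, and by~\eqref{eq:v} tested with the restriction of $\tilde\xi$ to $\Pc$,
\[\|\eta*V\|^2=\int_{Q_L}(\nu\cdot\nabla\tilde\xi)\,\dn v\,dm=\int_{Q_L}g\,\dn\tilde\xi\,dm+\int_{Q_L}(\nu\cdot\nabla\tilde\xi-\dn\tilde\xi)\,\dn v\,dm.\]
On the face from $y$ to $z$, the quantity $\dn\tilde\xi$ is the average of $\nu\cdot\nabla\tilde\xi$ over the segment $[y,z]\subset B_*(x)$. Hence $|\dn\tilde\xi|\le[\xi]_1$ and $|\nu\cdot\nabla\tilde\xi-\dn\tilde\xi|\lesssim\vr^\e[\xi]_2$. By~\eqref{eq:test},
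\[\|\eta*V\|\lesssim\|\vr^{1+C\e}g\|_m+\|\vr^{C\e}\dn v\|_m.\]
Inserting this into~\eqref{eq:cacc} and using $\vr\ge R$, we find
\[\|\vr^{\frac12}\dn v\|_m\lesssim R^{-\frac12+C\e}\|\vr^{1+C\e}g\|_m+R^{-1+C\e}\|\vr^{\frac12}\dn v\|_m.\]
For $R_0$ large enough, the last term can be absorbed.

\step3 Close pairs of sites: proof of~\eqref{eq:current}.\\
The difficulty is that $d\Hc=\ell^{-1}dm$ and that $\ell$ can be small. Let $\delta:=(1+\mu(B_2(y)))^{-1}$, so that $\delta^{-1}\lesssim\vr(y)^{C\e}$. Link two sites when their distance is less than $\delta$, and let $S$ be the connected component of $y$. Then $S\subset B(y)$, since a simple path leaving $B(y)$ would visit more than $\mu(B_2(y))$ sites of $B_2(y)$.

For distinct sites $a,z$, define the current $J_{az}:=\Hc(I_a\cap I_z)\,(v_z-v_a)/|z-a|$. It is antisymmetric, and~\eqref{eq:v} gives $|\sum_zJ_{az}|\le\int_{\partial I_a}|g|\,d\Hc$. Sum $\sum_zJ_{az}$ over $a\in S_-:=\{a\in S:v_a\le v_y\}$. Currents inside $S_-$ cancel, and those from $S_-$ to $S\setminus S_-$ are nonnegative. Therefore
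\[\sum_{z\in S}(J_{yz})_+\le\sum_{a\in S}\int_{\partial I_a}|g|\,d\Hc+\sum_{a\in S}\sum_{z\notin S}|J_{az}|.\]
The same bound holds for the negative parts. On faces between $S$ and its complement we have $\ell\ge\delta$, so the double sum is at most $\delta^{-1}\int_{B_*(y)}|\dn v|\,dm$. The left-hand side of~\eqref{eq:current} equals $\sum_z|J_{yz}|$, and the claim follows from~\eqref{eq:geom}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:fluc}}
We may assume $\e\ll1$, and it suffices to prove the estimate with $C\e$ in place of $\e$. Let $R$ be as in Lemma~\ref{lem:apriori}(i), with $R_0$ as in Section~\ref{sec:weight}. Let $g,v$ be as in Lemma~\ref{lem:sens}, and set
\[\Theta:=(R/\vr)^d,\qquad M:=(R/r)\,R^{\frac d2}.\]
We proceed in four steps.

\step1 Proof that for $0\le\beta\le\frac12$,
\begin{equation}\label{eq:gv}
\|\vr^\beta g\|_m+\|\vr^\beta\dn v\|_m\lesssim MR^{\beta+C\e}.
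\end{equation}
Since $R\ge r$, we have $\theta\le\Theta$ and $(r+|x|_L)^{-1}\le(R/r)\vr^{-1}$. For $y\in B_*(x)$, assumption~\eqref{eq:class} thus gives
\begin{equation}\label{eq:Phi}
|\nabla_y\Phi(x,y)|+\vr(x)\,|\nabla_y\Phi(x,y)-A(x)(y-x)|\lesssim\tfrac Rr\,\vr(x)^{2\e}\,\Theta(x).
\end{equation}
In particular, $|g|\lesssim\frac Rr\vr^{2\e}\Theta$. As $d\ge3$, estimate~\eqref{eq:fub} with $\sigma'=dx$ yields
\begin{equation}\label{eq:Theta}
\|\vr^\beta\Theta\|_\sigma\lesssim R^{\frac d2+\beta+C\e}\qquad\text{for $0\le\beta\le\tfrac54$ and $\sigma\in\{dx,\mu,m\}$}.
\end{equation}
This proves the bound on $g$. The bound on $\dn v$ follows from~\eqref{eq:weighted} and $\vr^\beta\le R^{\beta-1/2}\vr^{1/2}$.

\step2 Individual motions: proof that
\begin{equation}\label{eq:indiv}
\sum_n|\nabla_nY|^2\lesssim M^2R^{C\e}.
\end{equation}
Moving only $y=X_n$ and its periodic copies in~\eqref{eq:sens}, we get
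\[|\nabla_nY|\le\int_{I_y}|\nabla_y\Phi(x,y)|\,dx+\vr(y)^\e\int_{\partial I_y}|g-\dn v|\,d\Hc.\]
By~\eqref{eq:Phi}, \eqref{eq:geom}, and~\eqref{eq:current},
\[|\nabla_nY|^2\lesssim\vr(y)^{C\e}\Big(\big(\tfrac Rr\big)^2\Theta(y)^2+\int_{B_*(y)}|\dn v|^2\,dm\Big).\]
Summing over $n$ and using~\eqref{eq:fub}, \eqref{eq:Theta}, and~\eqref{eq:gv}, we obtain~\eqref{eq:indiv}.

For fixed $r,L,\e$, the radius $R$ is bounded, because cells have diameter $O(L)$. Hence $Y$ has a bounded gradient outside the set where two points coincide. That set is a finite union of flat submanifolds of codimension $d\ge3$, so $Y$ extends to a Lipschitz function.

\step3 Collective motions: proof that
\begin{equation}\label{eq:coll}
\Nc[Y]\lesssim MR^{C\e}+\big\|(r+|\cdot|_L)^\e\,\theta\,(\psi-\psi(0))\big\|.
\end{equation}
Let $\|\nabla^2\xi\|\le1$, and apply Lemma~\ref{lem:sens} with $\dot y=\nabla\tilde\xi(y)$:
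\[\sum_n\nabla\tilde\xi(X_n)\cdot\nabla_nY=\int_{Q_L}\nabla\tilde\xi(T)\cdot\nabla_y\Phi(x,T)\,dx+\int_{Q_L}(g-\dn v)(b+\dn\tilde\xi)\,dm.\]
The second term is the nonlinear response. By~\eqref{eq:tau} and~\eqref{eq:gain}, we have $|b+\dn\tilde\xi|\lesssim\vr^\e[\xi]_2$. By~\eqref{eq:test} and~\eqref{eq:gv}, this term is $O(MR^{C\e})$.

The first term is the linear response. We replace $\nabla\tilde\xi(T(x))$ by $\nabla\tilde\xi(x)$, and then $\nabla_y\Phi(x,T(x))$ by $A(x)D(x)$. By~\eqref{eq:Phi}, \eqref{eq:test}, and~\eqref{eq:Theta}, the total error is bounded by
\[C\,\tfrac Rr\int_{Q_L}\vr^{3\e}\,\Theta\,\big([\xi]_2+\vr^{-1}[\xi]_1\big)\lesssim MR^{C\e}.\]
As $D=\nabla\psi$, the remaining term is
\[\int_{Q_L}\nabla\tilde\xi\cdot A\nabla\psi=-\int_{Q_L}(\psi-\psi(0))\,\nabla\cdot(A^T\nabla\tilde\xi).\]
By~\eqref{eq:class}, $|\nabla\cdot(A^T\nabla\tilde\xi)|\lesssim\theta\,(|\nabla^2\tilde\xi|+(r+|\cdot|_L)^{-1}|\nabla\tilde\xi|)$. The Cauchy--Schwarz inequality and~\eqref{eq:hardy} now give~\eqref{eq:coll}.

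\step4 Conclusion.\\
Let $p\ge2$ be a power of two. By Lemma~\ref{lem:apriori}(i), $\|MR^{C\e}\|_{\Lp p}\lesssim_pr^{d/2+C\e}$. By Minkowski's inequality and Lemma~\ref{lem:apriori}(ii), the $\Lp p$ norm of the last term in~\eqref{eq:coll} is bounded by
\[C_p\big\|(r+|\cdot|_L)^{2\e}\,\theta\,\kappa_d(\langle\cdot\rangle)\big\|\lesssim_pr^{\frac d2+2\e}\,\kappa_d(r).\]
Inserting~\eqref{eq:indiv} and~\eqref{eq:coll} into Lemma~\ref{lem:var} concludes the proof.\qed

\subsection{Proof of Theorem~\ref{th:lin}(ii)}
Take $f=\nabla\xi$ with $\xi\in C_c^\infty(B)$ to be chosen, and let $\zeta$ be the periodization of $\xi(\cdot/r)$. With $\tau_x$ as in~\eqref{eq:tau}, we have $\mathcal E_r'(f)=r^{1-d}Y$, where $Y$ is associated with
\[\Phi(x,y):=\zeta(x)-\tau_x(y).\]
This function satisfies~\eqref{eq:class} up to a factor $Cr^{-2}$, and $\E Y=0$ by the proof of item~(i). We must show that $\|Y\|_{\Lp2}\gtrsim r^{d/2-2}\kappa_d(r)$. We proceed in three steps.

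\step1 Integration by parts.\\
Let a dot denote the derivative along $\dot y=\nabla\zeta(y)$, and set $S:=\sum_n\triangle\zeta(X_n)$. For any Lipschitz function $F$ of $X$, we have $\E[\dot F]=-\E[FS]$. By~\eqref{eq:ros}, $\|S\|_{\Lp4}\lesssim r^{d/2-2}$. For the present choice of $\Phi$, identity~\eqref{eq:tau} reads $b+\dn\zeta=-g$. Lemma~\ref{lem:sens}, \eqref{eq:gain}, and~\eqref{eq:v} then give
\begin{equation}\label{eq:Ydot}
\dot Y=\int_{Q_L}\nabla w(T)\cdot D-\|g-\dn v\|_m^2,\qquad w:=\tfrac12|\nabla\zeta|^2.
\end{equation}
The first term has zero mean, because $D$ is stationary and $\int_{Q_L}\nabla w=0$. Hence
\begin{equation}\label{eq:YS}
\E[YS]=\E\big[\|g-\dn v\|_m^2\big].
\end{equation}

\step2 Case $d\ge4$.\\
Choose $\xi$ with $\xi(x)=x_1x_2$ on $B_{1/2}$, and set $H:=e_1\otimes e_2+e_2\otimes e_1$. On a face between two sites in $B_{r/2}$, the function $g-\dn v$ equals $-r^{-2}x\cdot H\nu$ plus a constant. Let $t(\nu):=|H\nu-(\nu\cdot H\nu)\nu|$ be the slope of $x\mapsto x\cdot H\nu$ along the face. It vanishes only for a null set of directions $\nu$.

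By Lemma~\ref{lem:apriori}(i) and stationarity, there is $K\simeq1$ such that, for any $x_0$, the following holds with probability at least $\frac34$. The cell containing $x_0$ has at most $K$ faces, and it lies in $B_K(x_0)$ together with its site and the neighboring sites. As it has unit volume, one of its faces then has area at least $1/K$.

For $L>2K$, the expected number of pairs of sites in $B_K(x_0)$ with $\ell\,t(\nu)^2<\delta$ tends to zero with $\delta$, uniformly in $L$. Fix $\delta\simeq1$ so that it is at most $\frac14$. With probability at least $\frac12$, the ball $B_K(x_0)$ thus contains a face of area at least $1/K$ with $\ell\,t(\nu)^2\ge\delta$, whose two sites also lie in this ball.

A slab of width $s$ in the hyperplane of this face covers an area $O(s)$ of it. Hence $\int|x\cdot H\nu-c|^2\,d\Hc\gtrsim t(\nu)^2$ on the face, for any constant $c$. For $r\ge4K$ and $x_0\in B_{r/4}$, we conclude that
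\[\E\Big[\int_{B_K(x_0)}|g-\dn v|^2\,dm\Big]\gtrsim r^{-4}.\]
Integrating over $x_0$ and using~\eqref{eq:YS}, we get $\E[YS]\gtrsim r^{d-4}$. By the Cauchy--Schwarz inequality, $\|Y\|_{\Lp2}\gtrsim r^{d/2-2}$.

\step3 Case $d=3$.\\
Choose $\xi\not\equiv0$ radial and nonincreasing, so that
\[c_0:=\tfrac12\int_{\R^3}|\nabla\xi|^2\triangle\xi=\tfrac{8\pi}3\int_0^1s\,\xi'(s)^3\,ds\ne0.\]
Integration by parts with $F=YS$ gives $\E[S\dot Y]=-\E[YS^2]-\E[Y\dot S]$. We have $\E Y=0$, $\|S\|_{\Lp4}\lesssim r^{-1/2}$, and $\Var[\dot S]\lesssim r^{-5}$. Therefore
\[|\E[S\dot Y]|\lesssim r^{-1}\|Y\|_{\Lp2}.\]
We compute the left-hand side from~\eqref{eq:Ydot}. Theorem~\ref{th:lin}(i), applied to the test function $\frac12\nabla|\nabla\xi|^2$, shows that the first term of~\eqref{eq:Ydot} equals $\sum_nw(X_n)-\int_{Q_L}w$ up to $O(r^{-2+\e})$ in $\Lp2$. The second term is bounded by $\|g\|_m^2$, which is $O(r^{-1+\e})$ in $\Lp2$ by~\eqref{eq:gv}. Hence
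\[\E[S\dot Y]=\int_{Q_L}w\,\triangle\zeta+O(r^{-\frac32+\e})=c_0r^{-1}+O(r^{-\frac32+\e}).\]
Taking $\e=\frac14$, we get $\|Y\|_{\Lp2}\gtrsim1$ for $r\gg1$.\qed

\section{Scaling limit}

\begin{proof}[Proof of Theorem~\ref{th:gff}]
We proceed in two steps.

\step1 Finite-dimensional distributions.\\
Let $f\in C_c^\infty(\R^d)^d$. After a fixed rescaling, Theorem~\ref{th:lin}(i) applies to $f$, and $r^{-2+\e}\kappa_d(r)\to0$ for small $\e$. By~\eqref{eq:linear}, both $Z(f)$ and $Z'(f)$ therefore equal
\[r^{-\frac d2}\sum_n\phi^{L/r}(X_n/r)\]
up to an error that vanishes in $\Lp2$. Here $\phi^{L/r}$ is the mean-zero solution of $\triangle\phi^{L/r}=\nabla\cdot f$ on $Q_{L/r}$. It converges pointwise to $\phi_f$, and it is dominated by $C_f(1+|x|)^{1-d}$ on the fundamental cube. The variance of the sum is $\int_{Q_{L/r}}(\phi^{L/r})^2$, which thus converges to $\int_{\R^d}\phi_f^2$.

The summands are independent, centered, and $O(r^{-d/2})$. Lindeberg's theorem gives convergence in law to $\nabla\Psi(f)$. Joint convergence follows by linearity in $f$.

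\step2 Moment bounds and tightness.\\
We use the following inequality from~\cite[Section~2.2]{GH}: for non-integer $\gamma>0$, $p\ge1$, $K\gg1$, and any distribution $U$,
\begin{equation}\label{eq:sob}
\|U\|_{W^{-\gamma,p}(B_K)}^p\lesssim_{\gamma,p,K}\int_0^1s^{p\gamma}\,\|\eta_s*U\|_{L^p(B_{2K})}^p\,\frac{ds}s.
\end{equation}
Set $\gamma_0:=\frac d2-1$ if $U=Z$, and $\gamma_0:=d(1-\frac1p)\ge\frac d2$ if $U=Z'$. We claim that for all $p\le q<\infty$ and $0<s\le1$,
\begin{equation}\label{eq:mom}
\big\|\,\|\eta_s*U\|_{L^p(B_{2K})}\big\|_{\Lp q}\lesssim_{p,q,K}s^{-\gamma_0}.
\end{equation}

If $sr\ge1$, then Theorem~\ref{th:lin}(i), \eqref{eq:linear}, and stationarity give $\|\eta_s*U(x)\|_{\Lp q}\lesssim s^{1-d/2}$ for all $x$, in both cases. The claim follows by Minkowski's inequality.

If $sr<1$ and $U=Z$, the moment bounds on $D$ give $\|\eta_s*Z(x)\|_{\Lp q}\lesssim r^{d/2-1}\le s^{-\gamma_0}$.

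If $sr<1$ and $U=Z'$, we write $\eta_s*Z'(x)=r^{d/2-1}(\eta_{sr}*\mathcal M)(rx)$ with $\mathcal M:=\sum_y(\int_{I_y}D)\,\delta_y$. Young's inequality gives
\[\|\eta_{sr}*\mathcal M\|_{L^p(B(x))}\lesssim(sr)^{-\gamma_0}\,|\mathcal M|(B_2(x)).\]
The last factor has bounded moments by Lemma~\ref{lem:apriori}(i) and stationarity. Averaging over $x$, the left-hand side of~\eqref{eq:mom} is bounded by $Cr^{d/2-1}(sr)^{-\gamma_0}\lesssim s^{-\gamma_0}$. This proves~\eqref{eq:mom}.

By~\eqref{eq:sob}, \eqref{eq:mom}, and Minkowski's inequality, $U$ has bounded moments of all orders in $W^{-\gamma',p}(B_K)$ for every non-integer $\gamma'>\gamma_0$. For $\gamma'<\gamma$, this space embeds compactly into $W^{-\gamma,p}(B_K)$. We obtain the stated moment bounds and tightness, and Step~1 identifies the limit.
\end{proof}

\appendix
\section{Move-point variance inequality}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:var}]
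We may assume $\E F=0$. We proceed in three steps.

\step1 Representation of the variance.\\
Let $U$ be the mean-zero solution of $-\sum_n\triangle_nU=F$ on $Q_L^N$. It is symmetric, and
\begin{equation}\label{eq:boch}
\sum_{n,k}\E\big[|\nabla_n\nabla_kU|^2\big]=\E[F^2].
\end{equation}
Let $\mathcal S$ denote convolution with $\eta$ in every variable, and $\mathcal S_k$ convolution in every variable except the $k$th. Set $W:=\mathcal SU$, so that
\begin{equation}\label{eq:repr}
\E[F^2]=\E[F(F-\mathcal SF)]+\sum_n\E[\nabla_nF\cdot\nabla_nW].
\end{equation}
In Fourier variables, $1-\prod_n\hat\eta(\omega_n)\le\sum_n(1-\hat\eta(\omega_n))\le\sum_n|\omega_n|^2$. The first term of~\eqref{eq:repr} is therefore at most $\sum_n\E[|\nabla_nF|^2]$.

\step2 Approximation by a collective motion: case $p=2$.\\
Let $X^{k\to z}$ be obtained from $X$ by replacing $X_k$ with $z$. Define the random function
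\[\xi(z):=\frac1N\sum_k(\mathcal S_kU)(X^{k\to z}),\qquad\text{so that}\qquad(\eta*\xi)(z)=\frac1N\sum_kW(X^{k\to z}).\]
As $|Q_L|=N$, Jensen's inequality and~\eqref{eq:boch} give
\begin{equation}\label{eq:xi}
\E\big[\|\nabla^2\xi\|^2\big]\le\sum_k\E\big[|\nabla_k^2U|^2\big]\le\E[F^2].
\end{equation}
Since $W$ is symmetric, $\nabla_kW=\nabla_nW$ at the configuration $X^{k\to X_n}$. Hence
\[\rho_n:=\nabla_nW(X)-\nabla(\eta*\xi)(X_n)=\frac1N\sum_{k\ne n}\Big(\nabla_nW(X)-(\nabla_nW)(X^{k\to X_n})\Big).\]
The $k$th summand is bounded by the oscillation over $Q_L$ of $\eta*w_{nk}$, where
\[w_{nk}(z):=(\nabla_n\mathcal S_kU)(X^{k\to z}).\]
Since $d\ge3$, the Poincar\'e--Sobolev inequality bounds this oscillation by $C\|\nabla w_{nk}\|$, uniformly in $L$. Moreover, $\E[\|\nabla w_{nk}\|^2]\le N\,\E[|\nabla_k\nabla_nU|^2]$. By Jensen's inequality and~\eqref{eq:boch},
\begin{equation}\label{eq:rho}
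\sum_n\E[|\rho_n|^2]\lesssim\sum_{n\ne k}\E\big[|\nabla_k\nabla_nU|^2\big]\le\E[F^2].
\end{equation}
By the definition of $\Nc[F]$,
\[\sum_n\nabla_nF\cdot\nabla_nW\le\Nc[F]\,\|\nabla^2\xi\|+\sum_n|\nabla_nF|\,|\rho_n|.\]
We insert this into~\eqref{eq:repr} and use~\eqref{eq:xi}, \eqref{eq:rho}, and Young's inequality. The result is
\begin{equation}\label{eq:var2}
\Var[F]\lesssim\E[\mathcal G[F]^2],\qquad\mathcal G[F]^2:=\sum_n|\nabla_nF|^2+\Nc[F]^2.
\end{equation}

\step3 Higher moments.\\
For $p\ge4$, the chain rule gives $\mathcal G[|F|^{p/2}]=\frac p2|F|^{p/2-1}\mathcal G[F]$. Applying~\eqref{eq:var2} to $|F|^{p/2}$ and using H\"older's inequality, we find
\[\|F\|_{\Lp p}^p\le\|F\|_{\Lp{p/2}}^p+Cp^2\,\|F\|_{\Lp p}^{p-2}\,\|\mathcal G[F]\|_{\Lp p}^2.\]
Thus $\|F\|_{\Lp p}\lesssim_p\|F\|_{\Lp{p/2}}+\|\mathcal G[F]\|_{\Lp p}$, and the conclusion follows by induction.
\end{proof}

\end{document}
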